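# Modified scattering for large solutions of the repulsive Vlasov–Poisson system, with or without a conducting wall

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional repulsive Vlasov–Poisson system in the whole space, or in an arbitrary convex domain with a conducting wall. We assume neither smallness nor symmetry. The modified profile converges strongly, locally in its position variable. Its limit carries the entire absolutely continuous part of the asymptotic velocity distribution: almost every surviving particle scatters, unless its limiting velocity lies in a set of Hausdorff dimension at most 5/2. In the whole space we also improve the Illner–Rein–Perthame estimate by a power of time and find the exact asymptotics of the field in $L^2$. For the quantum (Hartree) version of the system we prove modified scattering for large data with no exceptional part.

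## 1. Introduction

Let $D\subset\mathbb R^3$ be open and convex with $0\in D$. The case $D=\mathbb R^3$ is allowed. Let $G_D\ge0$ be its Dirichlet Green function, extended by zero. For $t\ge1$ we consider
$$
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=-\nabla G_D\rho,\qquad \rho=\int f\,dv,\qquad f(1)=f_0\ge0,
$$
with no inflow through $\partial D$.

A *solution* is a bounded $f$, with bounded support on bounded time intervals, obtained by transporting $f_0$ along the characteristics $\dot X=V$, $\dot V=E(t,X)$. A particle is removed when it first reaches $\partial D$. The field is then bounded and locally log-Lipschitz in $D$, so the characteristic flow is unique and preserves volume. Classical solutions with compact support are included.

We label particles by $\omega\in\{f_0>0\}$ and write $dm=f_0\,dx\,dv$. Put
$$
\mathcal C=\bigcap_{s>0}\overline{sD},\qquad D_\infty=\operatorname{int}\mathcal C,\qquad \Gamma(t,v)=\int_1^t\tau E(\tau,\tau v)\,d\tau\quad(v\in D_\infty).
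$$

### Previous results

In $\mathbb R^3$, sharp decay and modified scattering are known for small data [BD, CK, IPWW, FOPW] and in spherical symmetry [Ho, Pa1]. They are also known under an a priori decay assumption on $\|E\|_\infty$ [Pa2].

Huang, Pausader and Suzuki [HPS] proved modified scattering with a conducting wall. They assume small data, a $C^3$ convex wall at bounded distance from its asymptotic cone, and a bound on the Hessian of $G_D$. They list general convex domains, in particular a corner, as an open problem.

For general large data in $\mathbb R^3$, solutions are global [Pf], but their asymptotic behavior is a longstanding problem (see [Ca]). The basic estimate, due to Illner–Rein [IR] and Perthame [Pe], is
$$
\iint|x-tv|^2f\lesssim t,\qquad \|E\|_2\lesssim t^{-1/2},\qquad\|\rho\|_{5/3}\lesssim t^{-3/5}.\tag{1.1}
$$
Yang [Ya] obtained $\|E\|_\infty\lesssim t^{-1/6+}$. Z. Wang recently improved the field decay [W1] and proved that velocities stay bounded [W2]. I know of no scattering theorem for general large data, and of no improvement of the exponents in (1.1).

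### New results

**Theorem 1.** *Let $D$ be as above, and let $f_0\ge0$ be bounded with bounded support. A global solution exists, and every global solution has the following properties.*

**(a)** *For almost every particle that is never absorbed, $V_\infty=\lim X(t)/t$ exists and lies in $\mathcal C$. Let $F_\infty$ be the distribution of $V_\infty$.*

**(b)** *There is $f_\infty\in L^1\cap L^\infty(\mathbb R^3\times D_\infty)$ such that, for every $R$,*
$$
f\big(t,\;y+tv-\Gamma(t,v),\;v\big)\longrightarrow f_\infty(y,v)\quad\text{in }L^1(B_R\times D_\infty).
$$

**(c)** *(Completeness.) There is a Borel set $\mathcal N$ of Hausdorff dimension at most $5/2$ such that*
$$
F_\infty=\Big(\int f_\infty(y,v)\,dy\Big)dv+F_\infty|_{\mathcal N}.
$$
*For almost every surviving particle with $V_\infty\notin\mathcal N$, we have $V(t)\to V_\infty$, and $X(t)-tV(t)+\Gamma(t,V_\infty)$ converges. If $F_\infty$ is absolutely continuous, then (b) holds in $L^1(\mathbb R^3\times D_\infty)$.*

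**(d)** *Suppose $D\subset D_\infty+B_{R_0}$ for some $R_0$, as for $\mathbb R^3$, a half-space or a corner. Then (b) and (c) also hold with $\Gamma$ replaced by $(\log t)E_\infty(v)$, where $E_\infty=-\nabla G_{D_\infty}F_\infty$.*

**(e)** *If $\|f_0\|_\infty$ is small in terms of the radius of its support, then $\|E(t)\|_\infty\lesssim t^{-2}$ and $F_\infty$ is absolutely continuous.*

Part (c) is the main point: outside a Lebesgue-null set of velocities, no mass is lost in (b). Part (e) gives modified scattering in every convex domain for small compactly supported data.

**Theorem 2.** *There are absolute constants $\delta,C>0$ with the following property. Let $D=\mathbb R^3$, let $f$ be as in Theorem 1, and put $\mathcal H_1=\frac12\iint|x-v|^2f_0+\frac12\|E(1)\|_2^2$. Then*
$$
\iint|x-tv|^2f(t)\le C\mathcal H_1t^{1-\delta},\qquad
\big\|t^2E(t,t\,\cdot)-E_\infty\big\|_{2}^2\le C\mathcal H_1t^{-\delta}.
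$$
*In particular $\|\rho(t)\|_{5/3}\lesssim t^{-3(1+\delta)/5}$ and $t^{1/2}\|E(t)\|_2\to\|E_\infty\|_2$.*

The quantum version of the system is the Hartree equation
$$
i\partial_tu=-\tfrac12\Delta u+(G_D|u|^2)u,\qquad u|_{\partial D}=0.\tag{1.2}
$$
We let $u$ take values in $\ell^2$, which includes mixed states. In $\mathbb R^3$, modified scattering is known for small data [HN], and modified wave operators exist for large final states [GV]. For large initial data I know only of decay estimates, such as [HO].

**Theorem 3.** *Let $D$ be $\mathbb R^3$ or an open convex cone with vertex $0$. Let $u$ solve (1.2) with $u(1)\in H^1_0$ and $|x|u(1)\in L^2$, of any size. Then there is $w_+\in L^2(D)$ such that, with $\phi_\infty=G_D|w_+|^2$,*
$$
\Big\|u(t)-(it)^{-3/2}e^{\,i|x|^2/2t-i\phi_\infty(x/t)\log t}\,w_+(x/t)\Big\|_{2}\longrightarrow0 .
$$

**What is not proved.** For large classical data I do not show that $F_\infty(\mathcal N)=0$, nor that $\|E\|_\infty\lesssim t^{-2}$. I do not claim uniqueness or $C^1$ regularity in the presence of a wall.

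**Ideas.** For Theorem 1 we never bound the full field pointwise. By symmetry of the interaction kernel, the total force on a chosen family of particles is controlled by the field that *this family* generates. A Morawetz inequality bounds that field when the family's limiting velocities are well spread. For Theorem 2 we show that potential energy which a short transport could release must be dissipated. The multiplier is an optimal transport map, in the spirit of Serre's compensated integrability [Se]; convex transport also appears in [W2].

## 2. Preliminaries

### 2.1. Elementary estimates

Let $d(x)=\operatorname{dist}(x,D^c)$. Comparison with $\mathbb R^3$ and with a supporting half-space gives
$$
G_D(x,y)\le C\min(|x-y|,d(x))\,|x-y|^{-2}.
$$
The gradient estimate for positive harmonic functions then gives, with an absolute constant,
$$
|\nabla_xG_D(x,y)|\le C|x-y|^{-2}.\tag{2.1}
$$

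If a measure $\nu$ on $\mathbb R^3$ has mass $n$ and density at most $b$, then for every $v_0$,
$$
\int|v-v_0|^2d\nu\ge c\,n^{5/3}b^{-2/3}.\tag{2.2}
$$

For a curve $z$ on an interval $J$ and $r>0$, we have the Morawetz inequality
$$
\int_J|\dot z|^2\,\mathbf 1_{|z|\le r}\le3r\Big(2\sup_J|\dot z|+\int_J|\ddot z|\Big).\tag{2.3}
$$
Indeed, the derivative of $z\cdot\dot z/\sqrt{r^2+|z|^2}$ is at least $r^2|\dot z|^2(r^2+|z|^2)^{-3/2}-|\ddot z|$.

Finally, a sum over dyadic $r$ satisfies $\sum_r\min(Ar,Br^{-\theta})\lesssim_\theta A^{\theta/(1+\theta)}B^{1/(1+\theta)}$.

### 2.2. Global existence

*Local existence.* Consider the densities $0\le\varrho\le A\mathbf 1_{B_R}$ on $[1,1+\tau]\times D$. They form a convex weak-* compact set. Map $\varrho$ to the density obtained by transporting $f_0$, with absorption, in the field $-\nabla G_D\varrho$. By (2.1) this is a self-map when $A,R$ are large and $\tau$ is small. Schauder's theorem gives a solution once we check continuity.

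Let $\varrho_n\rightharpoonup\varrho$. The fields are uniformly bounded, locally equicontinuous in $x$, and converge weakly in $t$. Hence each trajectory converges to the limiting trajectory $X$ up to the exit time $\zeta$ of $X$. The exit times converge too, unless $X$ has a continuation in $\overline D$ past $\zeta$ with uniformly bounded acceleration.

In that case, concavity of $d$ gives $d(X(\zeta-u))\le Cu^2$ for small $u>0$. For $t\in[\zeta-2u,\zeta-u]$, both points $X(t\pm u)$ lie in $\overline D$. Thus $|V(t)\cdot n|\le Cu$, where $n$ is the normal at a boundary point nearest to $X(t)$. The particle therefore spends time $u$ in a fixed region of phase volume $O(u^3)$. By volume preservation, the labels that do so have measure $O(u^2)$. Letting $u\to0$ shows that the exceptional labels form a null set. This proves continuity.

*Continuation.* Suppose all speeds are at most $Q$ at time $t_0$, and $\int_J|\dot V|\le Q$ for all particles on $J=[t_0,t_1]$. Fix a particle, and let $n_r(t)$ be the mass within distance $r$ of it. Then $n_r\lesssim r^3Q^3$. Apply (2.3) to its position relative to each other particle, integrate in $m$, and use (2.2). This gives $\int_Jn_r^{5/3}\lesssim r^3Q$. By (2.1),
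$$
\int_J|\dot V|\lesssim\sum_r\min\big(|J|Q^3r,\ |J|^{2/5}Q^{3/5}r^{-1/5}\big)\lesssim|J|^{1/2}Q.
$$
The constants depend only on $\|f_0\|_1$ and $\|f_0\|_\infty$. By continuity, the maximal speed at most doubles over a fixed time. So the solution is global.

### 2.3. Pseudo-conformal variables

As in [FOPW], put
$$
s=1/t,\qquad q=X/t,\qquad p=X-tV .
$$
The map $\omega\mapsto(q,p)$ preserves volume, and $V=q-sp$. Let $\mu_s$ be the distribution of $q(s)$ over the particles not yet absorbed. Put $\phi_s=G_{sD}\mu_s$ and $E_s=-\nabla\phi_s=t^2E(t,t\,\cdot)$. With primes denoting $d/ds$,
$$
q'=p,\qquad p'=s^{-1}E_s(q),\qquad V'=-E_s(q).
$$
After absorption we freeze $q$ and set $p=0$. Define
$$
K=\tfrac12\int|p|^2dm,\qquad \mathcal H(s)=sK+\tfrac12\int\phi_s\,d\mu_s .
$$

Almost no pair of particles collides, because $|q-\tilde q|^{-2}$ is integrable over pairs and compact time intervals. For a non-colliding pair,
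$$
\frac d{ds}G_{sD}(q,\tilde q)\ge p\cdot\nabla_1G_{sD}+\tilde p\cdot\nabla_2G_{sD},
$$
since $sD$ increases with $s$. The Green function vanishes at absorption, and absorption only removes kinetic energy. Hence $\mathcal H'\ge K$ in distributions, with equality if $D=\mathbb R^3$. This is the law behind (1.1). It gives
$$
A(s):=\int_0^sK\le\mathcal H(1),\qquad sK(s)\le\mathcal H(1),\qquad\|\mu_s\|_{5/3}\lesssim s^{-3/5},\tag{2.4}
$$
where the last bound uses (2.2).

By Cauchy–Schwarz, for almost every particle,
$$
\int_0^s|p|\le C_\omega s^{1/2},\qquad\text{with }\int C_\omega^2\,dm<\infty.\tag{2.5}
$$
So $q(0)=\lim_{s\to0}q(s)$ exists. For surviving particles it lies in $\mathcal C$, which proves (a). By (2.4), also $V\to V_\infty$ in measure on the surviving particles.

## 3. Proof of Theorem 1

Define
$$
\mathcal N=\partial\mathcal C\ \cup\ \Big\{v:\ \sup_{r>0}r^{-\gamma}F_\infty(B_r(v))=\infty\ \text{ for every }\gamma>5/2\Big\}.
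$$
The Vitali covering lemma gives $\dim\mathcal N\le5/2$. Call a surviving particle *regular* if $V_\infty\notin\mathcal N$. Write
$$
e_s^\lambda(x)=\int_{|x-y|\le\lambda}|x-y|^{-2}\,d\mu_s(y).
$$

### 3.1. The main estimate

Fix $\gamma=\frac52+5\kappa$ with $0<\kappa\le\frac1{10}$, and fix $0<\alpha\le\frac12$. Let $\Omega$ be a set of surviving particles such that, for all $v,r,s$,
$$
m\{\omega\in\Omega:V_\infty\in B_r(v)\}\le Lr^\gamma,\qquad \int_0^s|p|\le Ls^{1-\alpha}\ \text{ on }\Omega.\tag{3.1}
$$
For $S\le1$ put $I=[S/2,S]$, $Q=S^{-\alpha}$ and $\ell=SQ$.

For $\omega\in\Omega$ we have $\min_I|p|\le2LQ$. Start from the first minimizing time. Extend in each direction until $\int|p'|$ reaches $Q$ or $I$ ends. Call the resulting interval $J(\omega)$. On it,
$$
|p|\lesssim Q,\qquad\int_{J(\omega)}|p'|\le2Q,\qquad|q-V_\infty|\le L\ell .
$$

**Lemma 4.** *For $\ell\le\lambda\le1$, with a constant independent of $S$ and $\lambda$,*
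$$
\int_\Omega\int_{J(\omega)}e_s^\lambda(q(s))\,\frac{ds}s\,dm\lesssim\lambda^{1/2}+S^{\kappa-\alpha}.
$$

*Proof.* Let $\varrho_s$ be the distribution of $q(s)$ over $\{\omega\in\Omega:s\in J(\omega)\}$. By Fubini, the left side equals
$$
\int_I\frac{ds}s\int d\mu_s(y)\int_{|x-y|\le\lambda}\frac{d\varrho_s(x)}{|x-y|^2}.\tag{3.2}
$$
For $r\ge\ell$, (3.1) gives $\varrho_s(B_r(y))\lesssim r^\gamma$. So distances above $\ell$ contribute $O(\lambda^{\gamma-2})=O(\lambda^{1/2})$.

For distances below $\ell$, tile $\mathbb R^3$ by cubes of side $\ell$. Fix one cube $\Delta$, and for $r\le\ell$ put
$$
n_r(s)=\sup_{y\in\Delta}\varrho_s(B_r(y)).
$$
Only particles with $V_\infty$ within $(L+1)\ell$ of $\Delta$ contribute. Their total mass is $O(\ell^\gamma)$.

For each pair of these particles, apply (2.3) to $q-\tilde q$ on $J(\omega)\cap J(\tilde\omega)$, with radius $2r$. Then integrate over the pairs. The particles in a ball of radius $r$ have a $p$-distribution of density $O(r^3)$, so (2.2) bounds the left side from below. We obtain
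$$
\int_In_r^{8/3}\,r^{-2}\,ds\lesssim rQ\ell^{2\gamma}.
$$
Also $n_r\lesssim r^3Q^3$. By Hölder's inequality,
$$
\sum_{r\le\ell}\int_I\frac{n_r}{r^2}\,\frac{ds}s
\lesssim\sum_r\min\Big(Q^3r,\ \big(Q\ell^{2\gamma}/S\big)^{3/8}r^{-7/8}\Big)
\lesssim Q\big(Q^3\ell^{2\gamma}/S\big)^{1/5}.\tag{3.3}
$$

Now write the $\mu_s$-integral in (3.2) as an integral over all particles. During $I$, a particle visits at most $C(1+\ell^{-1}\int_I|p|)$ cubes. By (2.5), the $m$-integral of this number is $O(S^{-1/2}/Q)$. Each visited cube contributes at most (3.3). Distances below $\ell$ therefore contribute at most
$$
CS^{-1/2}\big(Q^3\ell^{2\gamma}/S\big)^{1/5}=CS^{\frac3{10}-\frac85\alpha+2\kappa(1-\alpha)}\le CS^{\kappa-\alpha},
$$
where we used $\alpha\le\frac12$. ∎

**Lemma 5.** *Put $\lambda(s)=s^{1/8}$. Almost every regular particle satisfies*
$$
|p(s)|\le C_\omega s^{-1/10},\qquad\int_0^1e_s^{\lambda(s)}(q(s))\,\frac{ds}s<\infty.
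$$

*Proof.* The regular particles are covered by countably many sets on which the first condition in (3.1) holds. Fix one such set. Suppose that $\int_0^s|p|\le C_\omega s^{1-\alpha}$ almost everywhere on it. By (2.5), this is true for $\alpha=\frac12$.

Restrict to $\{C_\omega\le L\}$, with $L$ arbitrarily large, and apply Lemma 4 with $\lambda=1$. Since $|p'|\lesssim s^{-1}(1+e_s^1(q))$,
$$
\int_\Omega\int_{J(\omega)}|p'|\,ds\,dm\lesssim1+S^{\kappa-\alpha}.
$$
Take any $\beta$ with $\max(0,\alpha-\kappa)<\beta<\alpha$. By the Borel–Cantelli lemma, for almost every particle and all small dyadic $S$,
$$
\int_{J(\omega)}|p'|\le S^{-\beta}<Q.
$$
This forces $J(\omega)=I$. Summing over dyadic intervals gives $|p(s)|\le C_\omega s^{-\beta}$. Thus the hypothesis holds with $\beta$ in place of $\alpha$.

After finitely many steps we reach $\alpha=\kappa/2$, which gives the first assertion. Apply Lemma 4 once more, with this $\alpha$ and $\lambda=S^{1/8}$. The bound $S^{1/16}+S^{\kappa/2}$ is summable over dyadic $S$, and eventually $J(\omega)=I$. This gives the second assertion. ∎

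### 3.2. Scattering of trajectories

Extend $E_s$ by zero. Let $\bar E_s=E_s*\eta_{\lambda(s)}$, where $\eta_\lambda$ is a radial mollifier supported in $B_\lambda$. By (2.1), $|\nabla\bar E_s|\lesssim s^{-3/8}$.

In $sD$, the field $E_s$ is the Newtonian field of $\mu_s$ plus a harmonic field. By the mean value property, on any compact subset of $D_\infty$ and for small $s$,
$$
|E_s-\bar E_s|\le e_s^{\lambda(s)},\qquad\text{and}\qquad\|e_s^{\lambda(s)}\|_{L^1(\mathbb R^3)}\lesssim s^{1/8}.\tag{3.4}
$$

Put $\bar\Gamma(t,v)=\int_{1/t}^1\bar E_s(v)\,ds/s$. For almost every regular particle, Lemma 5 gives
$$
|q-V_\infty|+|V-V_\infty|\le C_\omega s^{9/10},\qquad\int_0^1|E_s(q)-\bar E_s(V_\infty)|\,\frac{ds}s<\infty.
$$
Hence $p+\bar\Gamma(t,V_\infty)$ has a limit $Y$. The function $\bar\Gamma(t,\cdot)$ has Lipschitz constant $O(t^{3/8})$. Therefore
$$
\Psi_t:=\big(X-tV+\bar\Gamma(t,V),\,V\big)\longrightarrow\Psi:=(Y,V_\infty)\tag{3.5}
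$$
almost everywhere on the regular particles. Each $\Psi_t$ is injective and preserves volume.

**Lemma 6.** *After removal of a null set, $\Psi$ is injective and preserves volume.*

*Proof.* It suffices to consider $V_\infty\in B$, where $B$ is an open ball with $\overline{4B}\subset D_\infty$. Interior elliptic estimates and (2.4) give $\|\nabla E_s\|_{L^{5/3}(3B)}\lesssim s^{-3/5}$. As in [CD], let $k_s$ be a constant multiple of the maximal function of $|\nabla E_s|\mathbf 1_{3B}$. Then
$$
|E_s(x)-E_s(y)|\le|x-y|\big(k_s(x)+k_s(y)\big)\quad(x,y\in B),\qquad\|k_s\|_{L^1(B)}\lesssim s^{-3/5}.
$$
The particles with $|p|\le Ls^{-1/10}$ have $q$-density $O(s^{-3/10})$. Since $\frac35+\frac3{10}<1$, the function $k_s(q(s))$ is integrable near $s=0$ for almost every particle under consideration.

Fix a small $\varepsilon$. Let $H_S$ be the set of these particles for which $q(s)\in B$ on $(0,S]$ and $\int_0^Sk_s(q)\le\varepsilon$. The sets $H_S$ increase to full measure as $S\downarrow0$. For two particles in $H_S$, write $[\,\cdot\,]$ for the difference of their values. For $s\le S$,
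$$
\big|[V](s)-[V](S)\big|+s\big|[p](s)-[p](S)\big|\le4\varepsilon\sup_{(0,S]}|[q]|.
$$
Since $q=V+sp$, we get $\sup|[q]|\le2\big(|[V](S)|+S|[p](S)|\big)$. So the map
$$
(V(S),Sp(S))\mapsto(V_\infty,Sp(S))
$$
differs from the identity by a $C\varepsilon$-Lipschitz map.

If the two particles have the same $V_\infty$, then $[p]\to[Y]$ and $|[q](s)|\le s\sup|[p]|$. Hence $|[p](s)-[p](S)|\le2\varepsilon\sup|[p]|$. So for fixed $V_\infty$, the map $p(S)\mapsto Y$ also differs from the identity by a $C\varepsilon$-Lipschitz map.

Thus $\Psi$ is injective on $H_S$, and by Fubini it distorts volume by a factor $1+O(\varepsilon)$. Let $S\to0$, and then $\varepsilon\to0$. ∎

### 3.3. Proof of (b) and (c)

Restrict $f_0$ to the regular particles. By (3.5), $f_0\circ\Psi_t^{-1}$ converges weakly to $f_0\circ\Psi^{-1}$, both being extended by zero. By Lemma 6, all these functions have the same $L^1$ and $L^2$ norms. The convergence is therefore strong in $L^2$ and in $L^1$. The $v$-marginal of the limit is $F_\infty|_{\mathcal N^c}$, so this measure is absolutely continuous.

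We have $\Gamma(t,v)=\int_{1/t}^1E_s(v)\,ds/s$. By (3.4), $\Gamma-\bar\Gamma$ converges for Lebesgue-almost every $v\in D_\infty$. Translations in $y$ are continuous in $L^1$. We may therefore replace $\bar\Gamma$ by $\Gamma$, which only shifts $Y$ by a function of $V_\infty$.

It remains to treat the other particles. The mass absorbed after time $t$ tends to zero. For the particles with $V_\infty\in\mathcal N$, take any open set $O\supset\mathcal N$. Their contribution to the profile on $\{|y|\le R\}$ is at most
$$
\|f_0\|_\infty|B_R|\,|O|+m\{V_\infty\in\mathcal N,\ V(t)\notin O\}.
$$
The second term tends to zero, and $|O|$ can be taken arbitrarily small. If $F_\infty$ is absolutely continuous, these particles have no mass at all. This proves (b) and (c).

### 3.4. Proof of (d)

Fix a ball $B\Subset D_\infty$. Put $u_s(y)=\int_BG_{sD}(x,y)\,dx$, and define $u_0$ in the same way with $D_\infty$. By (2.1), these functions are uniformly Lipschitz.

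By convexity, every point outside $D_\infty$ is within $sR_0$ of $(sD)^c$. Thus $u_s\lesssim s$ outside $D_\infty$. The maximum principle gives $0\le u_s-u_0\lesssim s$ everywhere. Absorbed particles have $q(0)\notin D_\infty$. Hence, by (2.1) and (2.5),
$$
\|\phi_s-G_{D_\infty}F_\infty\|_{L^1(B)}\lesssim s+\int|q(s)-q(0)|\,dm\lesssim s^{1/2}.
$$
Mollify at scale $s^{1/8}$, and use the analogue of (3.4) for $F_\infty$. This gives $\|\bar E_s-E_\infty\|_{L^1(B/2)}\lesssim s^{1/8}$ for small $s$. So $\bar\Gamma-(\log t)E_\infty$ converges almost everywhere, and we change the correction as in §3.3.

### 3.5. Proof of (e)

Let $\varepsilon=\|f_0\|_\infty$ and $|p(1)|\le R$. Assume, as a bootstrap hypothesis, that $|p(\sigma)|\le2R\sigma^{-1/8}$ for $\sigma\in[s,1]$.

For $r\le1$ put $\sigma=\max(s,r^{8/7})$. The particles in a ball of radius $r$ at time $s$ lie in a ball of radius $Cr$ at time $\sigma$. Therefore
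$$
\mu_s(B_r(x))\lesssim\varepsilon r^3\sigma^{-3/8}\le\varepsilon r^{18/7}.
$$
By (2.1), $|E_s|\lesssim\varepsilon$. Thus $|p|\le R+C\varepsilon\log(1/s)$, which closes the bootstrap for small $\varepsilon$.

In the limit, $F_\infty(B_r(x))\lesssim r^{18/7}$. Since $18/7>5/2$, we get $F_\infty(\mathcal N)=0$. This completes the proof of Theorem 1. ∎

## 4. Proof of Theorem 2

In this section $D=\mathbb R^3$ and all constants are absolute. Let $W$ be the quadratic Wasserstein distance between measures of equal mass. Let $E_\mu$ be the Coulomb field of $\mu$, and put
$$
P(\mu)=\frac1{8\pi}\iint\frac{d\mu\,d\mu}{|x-y|}=\frac12\|E_\mu\|_2^2 .
$$
We measure the energy that a short transport can release by
$$
\mathcal R_h(\mu)=\sup_\sigma\Big[P(\mu)-P(\sigma)-\frac{W^2(\mu,\sigma)}{2h}\Big],\qquad
\mathcal R_h^*(\mu)=\sup_{H\ge h}\frac hH\,\mathcal R_H(\mu).
$$
Both are nondecreasing in $h$, and $0\le\mathcal R_h\le\mathcal R_h^*\le P$.

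We use Brenier's theorem [Br]: if $\mu$ is absolutely continuous, the optimal transport from $\mu$ to $\nu$ is a map $T=\nabla\psi$ with $\psi$ convex.

### 4.1. A static inequality

**Proposition 7.** *There are $C_0,\theta_0>0$ such that the following holds. Let $\mu$ have a bounded, compactly supported density, and let $h>0$.*

*(i) There is a compactly supported $\nu\le C_0/h$ with $W^2(\mu,\nu)\le Ch\,\mathcal R_h^*(\mu)$.*

*(ii) Let $\nu\le C_0/h$ be any compactly supported density of the same mass, and let $T$ be the optimal map from $\mu$ to $\nu$. For $0<\theta\le\theta_0$,*
$$
\int E_\mu\cdot(T-x)\,d\mu\ \ge\ c\,\theta^{-1/18}\,\mathcal R^*_{\theta h}(\mu)-C\big(\mathcal R_h^*(\mu)+W^2(\mu,\nu)/h\big).
$$

*Proof.* After multiplying the measures by $h$, we may assume $h=1$. Write $\mathcal R=\mathcal R_1^*(\mu)$ and $z=x-y$. Double integrals are taken against $d\mu(x)\,d\mu(y)$.

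**Step 1: a local scale.** Let $r(x)$ be the least $r\ge0$ such that
$$
\int(r+|z|)^{-3}d\mu(y)\le1.
$$
This function is bounded and 1-Lipschitz, and $\mu(B_{r(x)}(x))\le8r(x)^3$. At $\mu$-almost every point, $r(x)>0$ and equality holds above. We claim that
$$
\int r^2d\mu+\iint_{|z|\le r(x)}\frac1{|z|}\lesssim\mathcal R.\tag{4.1}
$$

Given a bounded function $a\ge0$, spread the mass at each $x$ uniformly over the sphere of radius $2a(x)$. By Newton's theorem, the interaction of $x$ and $y$ becomes at most $1/\max(|z|,2a(x))$. Hence
$$
\frac1{16\pi}\iint_{|z|\le a(x)}\frac1{|z|}\le\mathcal R_H(\mu)+\frac2H\int a^2d\mu.\tag{4.2}
$$
For $\lambda\le1$, take $a_\lambda(x)=\max\{a:\mu(B_a(x))\ge\lambda a^3\}$ and $H=64\pi/\lambda$. This gives $\int a_\lambda^2\,d\mu\lesssim\lambda^{-2}\mathcal R$.

Decompose the equality defining $r$ into dyadic shells. It shows that $2^kr(x)\le a_{\lambda_k}(x)$ for some $k\ge0$, where $\lambda_k=2^{-k/2}/32$. Thus $\int r^2d\mu\lesssim\sum_k2^{-k}\mathcal R$. Now (4.2) with $a=r$ and $H=1$ completes (4.1).

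To prove (i), spread the mass at $x$ uniformly over $B_{r(x)/2}(x)$. The resulting density is bounded by an absolute constant, because $r$ is 1-Lipschitz and $\mu(B_{r(y)}(y))\le8r(y)^3$. The cost is bounded by (4.1).

**Step 2: the far field.** Let $\chi$ be a Lipschitz cutoff, equal to $0$ on $[0,\frac18]$ and to $1$ on $[\frac14,\infty]$. Put
$$
w(x,y)=\chi\Big(\frac{|z|}{r(x)+r(y)}\Big),\qquad F(x)=\frac1{4\pi}\int w\,\frac z{|z|^3}\,d\mu(y).
$$
Then $w=0$ for $|z|\le r(x)/8$, and $w=1$ for $|z|\ge r(x)$. By the definition of $r$, we have $\int w|z|^{-3}d\mu(y)\lesssim1$ and $\operatorname{Lip}F\lesssim1$.

Move each point $x$ by $\tau F(x)$, with $\tau$ a small constant. Use Taylor's formula on the part of the energy weighted by $w$, and (4.1) on the rest. This gives
$$
\mathcal R_1(\mu)\ge(\tau-C\tau^2)\int|F|^2d\mu-C\mathcal R .
$$
Hence $\int|F|^2d\mu\lesssim\mathcal R$.

Define
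$$
\mathcal I=\iint(1-w)\,\frac{z\cdot(Tx-Ty)}{|z|^3}.
$$
The integrand is nonnegative because $T$ is monotone. Symmetrizing, and using the bounds just proved,
$$
\int E_\mu\cdot(T-x)\,d\mu\ge\frac{\mathcal I}{8\pi}-C\big(\mathcal R+W^2(\mu,\nu)\big).\tag{4.3}
$$

**Step 3: $\mathcal I$ controls the small scales.** We claim that for $\varepsilon\le1/40$,
$$
P_\varepsilon:=\iint_{|z|\le\varepsilon r(x)}\frac1{|z|}\lesssim\varepsilon^{1/3}\big(\mathcal I+\mathcal R+W^2(\mu,\nu)\big).\tag{4.4}
$$

Call $B_\ell(x)$ *admissible* if $0<\ell\le r(x)/20$. We choose balls $B_i=B_{\ell_i}(x_i)$ successively. Let $\mu^{(i)}$ be $\mu$ restricted to the complement of the earlier balls. Let $\Lambda_i$ be the supremum of $\ell^{-4/3}\mu^{(i)}(B_\ell(x))$ over admissible balls. Choose an admissible $B_i$ attaining at least half of this supremum. Put $\mu_i=\mu^{(i)}|_{B_i}$, with mass $m_i$.

If the process does not stop, then $m_i\to0$. Since $\mu$ has bounded density, $\Lambda_i\to0$ as well. In either case $\mu=\sum\mu_i$. Put
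$$
b_i^2=r(x_i)^2+m_i^{-1}\int|T-x|^2d\mu_i .
$$
By (4.1), $\sum m_ib_i^2\lesssim\mathcal R+W^2(\mu,\nu)$.

Let $X_0,\dots,X_4$ be independent with law $\mu_i/m_i$. Neither $X_0$ nor $TX_0$ concentrates near a line:

- For small $\eta$, a ball of radius $\eta\ell_i$ has probability $O(\eta^{4/3})$, by the choice of $B_i$. So $X_0$ lies within $c\ell_i$ of any given line with probability at most $1/2$.
- The law of $TX_0$ has density at most $C_0/m_i$, and gives probability at least $3/4$ to $B_{3b_i}(x_i)$. So $TX_0$ lies within $c(m_i/b_i)^{1/2}$ of any given line with probability at most $1/2$.

By the first fact, with probability at least $1/4$ the vectors $X_1-X_0$ and $X_2-X_0$ span a parallelogram of area at least $c\ell_i^2$. Given this, by the second fact, the projection of $TX_3-TX_4$ onto their plane has length at least $c(m_i/b_i)^{1/2}$ with probability at least $1/2$. Hence
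$$
\mathbb E\big|(X_1-X_0)\cdot(TX_3-TX_4)\big|\gtrsim\ell_i(m_i/b_i)^{1/2}.\tag{4.5}
$$

Put $g(x,y)=\psi(x)-\psi(y)-Ty\cdot(x-y)\ge0$. The scalar product in (4.5) equals
$$
g(X_0,X_3)-g(X_1,X_3)+g(X_1,X_4)-g(X_0,X_4).
$$
Also $g(x,y)+g(y,x)=z\cdot(Tx-Ty)$. So the left side of (4.5) is at most $2\,\mathbb E\,(X_1-X_0)\cdot(TX_1-TX_0)$. Since $w=0$ on $B_i\times B_i$,
$$
\mathcal I\gtrsim\sum_im_i^{5/2}\ell_i^{-2}b_i^{-1/2}\gtrsim\sum_im_i\Lambda_i^{3/2}b_i^{-1/2}.
$$

In $P_\varepsilon$, assign each pair to the earlier of the two pieces containing its points. Note that $|z|\le\varepsilon r(x)$ implies $|z|\le2\varepsilon r(y)$. By the definition of $\Lambda_i$,
$$
P_\varepsilon\le2\sum_i\int d\mu_i(x)\int_{|z|\le2\varepsilon r(x)}\frac{d\mu^{(i)}(y)}{|z|}\lesssim\varepsilon^{1/3}\sum_im_i\Lambda_ib_i^{1/3}.
$$
Young's inequality $\Lambda b^{1/3}\le\Lambda^{3/2}b^{-1/2}+b^2$ now gives (4.4).

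**Step 4: conclusion.** Transport $\mu$ optimally to an arbitrary $\sigma$. The pairs with $|z|\le\varepsilon\max(r(x),r(y))$ release energy at most $P_\varepsilon$.

For the other pairs, convexity of $t\mapsto t^{-1/2}$ gives, for any relative displacement $u$,
$$
\frac1{|z|}-\frac1{|z+u|}\le\frac{z\cdot u}{|z|^3}+\frac{|u|^2}{2|z|^3}.
$$
These pairs produce at $x$ the field $F(x)+O(\varepsilon^{-2}r(x))$. Over them, $\int|z|^{-3}d\mu(y)\lesssim\varepsilon^{-3}$. Therefore
$$
P(\mu)-P(\sigma)\le P_\varepsilon+C\varepsilon^{-2}\mathcal R^{1/2}\,W(\mu,\sigma)+C\varepsilon^{-3}W^2(\mu,\sigma).
$$
For small $\varepsilon$ this gives $\mathcal R_{\varepsilon^5}(\mu)\le P_\varepsilon+C\varepsilon\mathcal R$. By definition, $\mathcal R^*_{\varepsilon^6}(\mu)\le\max(\mathcal R_{\varepsilon^5}(\mu),\varepsilon\mathcal R)$. Take $\theta=\varepsilon^6$ and use (4.3) and (4.4). ∎

### 4.2. The decay iteration

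Here $\mathcal H(s)=sK+P(\mu_s)=\mathcal H(0+)+A(s)$ and $\mathcal H(1)=\mathcal H_1$. Put $\mu_0=F_\infty$. By lower semicontinuity, $P(\mu_0)\le\mathcal H(0+)$. Following the particles gives
$$
W^2(\mu_s,\mu_{s'})\le2|s-s'|\,|A(s)-A(s')|.\tag{4.6}
$$
The triangle inequality for $W$ gives
$$
\mathcal R_H(\mu)\le\mathcal R_{2H}(\mu')+P(\mu)-P(\mu')+\frac{W^2(\mu,\mu')}{2H}.
$$
Consequently, for $s\ge0$ and $s'>0$,
$$
\mathcal R_h^*(\mu_s)\le2\mathcal R_h^*(\mu_{s'})+s'K(s')+\Big(1+\frac{|s-s'|}h\Big)|A(s)-A(s')|.\tag{4.7}
$$

Let $S_n=\theta^n$, with $\theta$ small, and put $a_n=A(S_n)-A(S_{n+1})$. Choose $s_n\in[S_n/2,S_n]$ with $s_nK(s_n)\le2a_n$. Put $d_n=\mathcal R^*_{S_n}(\mu_{s_n})$.

Take $h=S_n$, and let $\nu$ be given by Proposition 7(i) for $\mu_{s_n}$. Put $\Phi(s)=\frac12W^2(\mu_s,\nu)$. By (4.6) and (4.7),
$$
\Phi(s)/h+\mathcal R_h^*(\mu_s)\lesssim d_n+a_n\qquad\text{on }[h/2,h].
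$$

Let $T_s$ be the optimal map from $\mu_s$ to $\nu$. At each time $s$, the function $\sigma\mapsto\frac12\int|q(\sigma)-T_s(q(s))|^2dm$ touches $\Phi$ from above. These functions have uniformly bounded second derivatives on $[h/2,h]$. Hence $\Phi$ is semiconcave, and in distributions
$$
\Phi''\le2K-s^{-1}\int E_s\cdot(T_s-x)\,d\mu_s .
$$

Test this against a smooth probability density $\zeta$ supported in $[h/2,h]$, with $\zeta\lesssim h^{-1}$ and $|\zeta''|\lesssim h^{-3}$. Proposition 7(ii) gives
$$
\int\zeta(s)\,\mathcal R^*_{\theta h}(\mu_s)\,ds\le C\theta^{1/18}(d_n+a_n).
$$
Apply (4.7) at scale $\theta h$ with $s=s_{n+1}$, and average in $s'$ against $\zeta$. Fixing $\theta$ small enough, we obtain
$$
d_{n+1}\le\tfrac12d_n+C(a_n+a_{n+1}).\tag{4.8}
$$

Next use $\mu_0$ as a competitor in $\mathcal R_{2h}(\mu_{s_n})\le2d_n$. With (4.6), this gives
$$
A(s_n)+\big[\mathcal H(0+)-P(\mu_0)\big]=s_nK(s_n)+P(\mu_{s_n})-P(\mu_0)\le2a_n+2d_n+\tfrac12A(s_n).\tag{4.9}
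$$
The bracket is nonnegative. Therefore $\sum_{k\ge n}a_k=A(S_n)\le5(a_n+d_n)$. Summing (4.8) now yields
$$
Z_n:=\sum_{k\ge n}(a_k+d_k)\le C(a_n+d_n)=C(Z_n-Z_{n+1}).
$$
So $Z_n$ decays geometrically. Since $a_0+d_0\le2\mathcal H_1$, we get $Z_n\le C\mathcal H_1S_n^\delta$ for an absolute $\delta>0$.

By (4.9), $\mathcal H(0+)=P(\mu_0)$. By (4.7), for all $s\in(0,1]$,
$$
A(s)+\mathcal R_s(\mu_s)+\mathcal R_s(\mu_0)\le C\mathcal H_1s^\delta.
$$
The first estimate of Theorem 2 follows from
$$
sK(s)=A(s)+P(\mu_0)-P(\mu_s)\le2A(s)+\mathcal R_s(\mu_0).
$$
For the second, let $\sigma=(\mu_s+\mu_0)/2$. It lies within distance $W(\mu_s,\mu_0)$ of both measures, so
$$
\tfrac14\|E_s-E_\infty\|_2^2=P(\mu_s)+P(\mu_0)-2P(\sigma)\le\mathcal R_s(\mu_s)+\mathcal R_s(\mu_0)+2A(s).
$$
The bound on $\|\rho\|_{5/3}$ follows from the first estimate and (2.2). ∎

## 5. Proof of Theorem 3

By (2.1) and Hardy's inequality, $\|G_D(u\cdot\bar v)\|_{W^{1,\infty}}\lesssim\|u\|_{H^1}\|v\|_{H^1}$. So the nonlinearity is locally Lipschitz on $H_0^1$. The standard theory [Cz] gives a unique global solution, continuous in $H_0^1\cap|x|^{-1}L^2$, and justifies the identities below.

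Write $u(t,x)=(it)^{-3/2}e^{i|x|^2/2t}w(1/t,x/t)$. Since $D$ is a cone,
$$
-i\partial_sw=-\tfrac12\Delta w+s^{-1}\phi_sw,\qquad\phi_s=G_D|w(s)|^2 .
$$
The norm $\|w\|_2$ is constant. With $K=\frac12\|\nabla w\|_2^2$, we again have $(sK+\frac12\|\nabla\phi_s\|_2^2)'=K$. Hence
$$
sK+\|\nabla\phi_s\|_2^2\lesssim1,\qquad A(S):=\int_0^SK\to0\quad(S\to0).
$$

Put $\Theta_s=\int_s^1\phi_\sigma\,d\sigma/\sigma$ and $\tilde w(s)=e^{i\Theta_s}w(s)$. As in Tsutsumi–Yajima [TY], we test against the profile at a fixed time $S$. To control the long-range phase, we first truncate it:
$$
g=w(S)\min\big(1,\ S^{-1/2}/|w(S)|\big).
$$
Then $\|g\|_\infty+\|\nabla g\|_2\lesssim S^{-1/2}$. The identity $\int|w|^3=\int\nabla\phi_s\cdot\nabla|w|$, used by Lions [Li], gives
$$
\|w(S)-g\|_2^2\le S^{1/2}\|w(S)\|_3^3\lesssim(SK(S))^{1/2}.
$$

For $s<S$, the potential terms cancel in the following derivative:
$$
\Big|\frac d{ds}\big\langle w(s),e^{-i(\Theta_s-\Theta_S)}g\big\rangle\Big|
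\le\|\nabla w(s)\|_2\big(\|\nabla g\|_2+\|g\|_\infty\|\nabla(\Theta_s-\Theta_S)\|_2\big)
\lesssim\sqrt{\frac{K(s)}S}\,\Big(1+\log\frac Ss\Big).
$$
By Cauchy–Schwarz, its integral over $(0,S)$ is $O(A(S)^{1/2})$. Since $\|\tilde w\|_2$ is constant,
$$
\|\tilde w(s)-\tilde w(S)\|_2^2=2\operatorname{Re}\big\langle\tilde w(S)-\tilde w(s),\tilde w(S)\big\rangle\lesssim A(S)^{1/2}+(SK(S))^{1/4}.
$$
Since $K$ is integrable, the right side tends to zero along some sequence $S\to0$. So $\tilde w(s)$ is Cauchy in $L^2$. Let $\tilde w_0$ be its limit, and put $\phi_\infty=G_D|\tilde w_0|^2$.

It remains to identify the phase. Let $|\varphi|\le1$ be supported in a ball $B$. By (2.1), $G_D\varphi$ is bounded and Lipschitz, with bounds depending only on $B$. The continuity equation for $|w|^2$ gives
$$
\Big|\int(\phi_s-\phi_\infty)\varphi\Big|\lesssim_B\int_0^s\|w\|_2\|\nabla w\|_2\lesssim s^{1/2}.
$$
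Thus $\int_0^1\|\phi_s-\phi_\infty\|_{L^1(B)}\,ds/s<\infty$. So $\Theta_s-\phi_\infty\log(1/s)$ converges almost everywhere to some function $\vartheta$. By dominated convergence,
$$
e^{i\phi_\infty\log(1/s)}w(s)\longrightarrow w_+:=e^{-i\vartheta}\tilde w_0\quad\text{in }L^2 .
$$
Since $|w_+|=|\tilde w_0|$, this is the assertion of Theorem 3. ∎
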